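\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ep}{\epsilon}
\newcommand{\mcl}{\mathcal}
\newcommand{\op}{\operatorname}
\newcommand{\Ov}{\operatorname{Ov}}
\newcommand{\dH}{d_{\operatorname{H}}}
\newcommand{\Chat}{\widehat{\mathbb C}}

\title{Quenched localization of the self-avoiding walk\\ on uniform random quadrangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the macroscopic shape of a self-avoiding walk on a uniform random quadrangulation is determined by the quadrangulation. Embed the map in the sphere by uniformization and sample two conditionally independent walks between the same two vertices, with any fugacity or any prescribed length. When the mesh of the embedding is small, the two walks are close in the Hausdorff distance with high probability. Hence the conditional law of the walk given the map cannot converge to SLE$_{8/3}$ on Liouville quantum gravity, in contrast with the annealed scaling limits of Gwynne and Miller. We also prove localization, in the graph metric, for their model of two free Boltzmann quadrangulations glued along a self-avoiding loop.
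\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

A \emph{self-avoiding walk} (SAW) is a path which visits no vertex twice. On a regular planar lattice, the critical SAW is conjectured to converge to SLE$_{8/3}$~\cite{LSW}. The model can also be put on a random planar map~\cite{DK}, and there a scaling limit is known. Gwynne and Miller~\cite{GM-saw,GM-gluing} proved that infinite SAW-decorated quadrangulations converge, as curve-decorated metric measure spaces, to $\sqrt{8/3}$-Liouville quantum gravity (LQG) surfaces decorated by SLE$_{8/3}$. In~\cite{GM-disk} they treated finite volume: a quadrangulation of the sphere decorated by a self-avoiding loop converges to a gluing of two Brownian disks. The corresponding conformal welding is described in~\cite{AHS} in terms of an SLE$_{8/3}$ loop on an LQG sphere.

These results are \emph{annealed}. The map and the walk are sampled together, so each map is weighted by its number of walks, and it is the joint law which converges. The lattice conjecture concerns one fixed graph. Its analog for random maps is the \emph{quenched} problem: sample a uniform quadrangulation, and find the limit of the conditional law of the SAW on it. In the continuum the SLE is independent of the surface, so the natural guess is that this conditional law converges to the law of SLE$_{8/3}$. For critical percolation on uniform triangulations the analogous guess is correct~\cite{HS}.

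We show that it is wrong for the SAW, however the length of the walk is tuned. The conditional law of the trace of the walk concentrates near a single compact set, which is a function of the map (Theorem~\ref{thm-main}). The same is true in the annealed model of~\cite{GM-disk} (Theorem~\ref{thm-glued}). In that model, therefore, all of the randomness of the limiting SLE is already present in the undecorated discrete map.

The source of this behavior is that a quadrangulation has parallel edges, whose multiplicities act on the walk as independent random weights. We prove a general criterion, in terms of the second moment of the intersection of two paths, under which such weights force the free energy of a family of paths to have large fluctuations. When the criterion holds for the walks which enter a region, their total weight is either much larger or much smaller than that of the walks which avoid it. We then check the criterion for \emph{every} family of macroscopic paths on a uniform quadrangulation. This is why we need no information about the critical fugacity or the exponents of the quenched walk.

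The relevance of disorder for the planar SAW is predicted by the Harris criterion~\cite{Harris,LDM}, and related effects have been seen in simulations of spin models on quenched random maps~\cite{JJ}. The closest rigorous works are the following two. Caraceni and Curien~\cite{CC} showed that the uniform infinite planar quadrangulation (UIPQ) and its version weighted by a two-sided SAW have mutually singular laws. Their argument detects a difference in volume growth which is also present in the continuum, so it does not rule out quenched convergence. Lacoin~\cite{Lacoin} showed that the number of SAWs on a supercritical percolation cluster of $\mathbb Z^2$ is exponentially smaller than its mean, and suggested that the trajectories should localize. For directed polymers, localization in the sense of overlaps is proved in~\cite{Chatterjee,Bates}.

Two ideas in our proof come from earlier work. We test the disorder against a quadratic form, as is done in~\cite{GLT,Lacoin} to compare a partition function with its mean. We use it instead to show that the partition function is not concentrated around any value. The use of free energy fluctuations to exclude the coexistence of two states goes back to Aizenman and Wehr~\cite{AW}.

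\subsection{Preliminary definitions}

\subsubsection{Quadrangulations and self-avoiding walks}

A \emph{quadrangulation} is a planar map whose faces all have degree four. Multiple edges are allowed. There are $q_n=2\cdot 3^n(2n)!/(n!(n+2)!)$ quadrangulations with $n$ faces and an oriented root edge, so $q_{n+1}/q_n\to12$.

Let $\mcl Q_n$ be the set of unrooted quadrangulations with $n$ faces and three distinct marked vertices $v_0,v_1,v_2$. These marked maps have no non-trivial orientation-preserving automorphisms. Thus $\#\mcl Q_n=q_n(n+2)(n+1)/4$, and a uniform element of $\mcl Q_n$ is obtained by marking three uniform distinct vertices of a uniform rooted quadrangulation and forgetting the root.

A path is a sequence of edges, and $|\gamma|$ is its length. For $Q\in\mcl Q_n$, let $\Gamma(Q)$ be either the set of SAWs from $v_0$ to $v_1$, or the set of self-avoiding loops through $v_0$ of length at least four. Our results hold for both choices.

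\begin{defn}
Let $\mathfrak w:\mathbb N\to[0,\infty)$. The \emph{SAW on $Q$ with length weight $\mathfrak w$} is the random element of $\Gamma(Q)$ chosen with probability proportional to $\mathfrak w(|\gamma|)$. If the total weight is zero, it is the trivial path at $v_0$.
\end{defn}

The choice $\mathfrak w(j)=x^j$ gives the SAW with fugacity $x$. An indicator function gives the uniform SAW of a prescribed length.

\subsubsection{Uniformization}

Making each face of $Q$ a unit square gives a piecewise flat surface $X(Q)$, which is a Riemann surface of genus zero. Let $\phi=\phi_Q:X(Q)\to\Chat$ be the conformal map which takes $(v_0,v_1,v_2)$ to $(0,\infty,1)$. Distances, areas and caps in $\Chat$ refer to the spherical metric $|dz|/(1+|z|^2)$. We write $\dH$ for the spherical Hausdorff distance and $\phi(\gamma)$ for the image of the vertex set of $\gamma$.

We define $\op{mesh}(Q)$ to be the supremum of the radii of the caps whose preimage under $\phi$ contains no vertex and meets at most two faces.

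\subsection{Main results}

\subsubsection{Localization on a uniform quadrangulation}

Let $Q$ be uniform on $\mcl Q_n$. Given $Q$, let $\gamma$ and $\gamma'$ be independent SAWs with a deterministic length weight $\mathfrak w$, which may depend on $n$.

\begin{thm}\label{thm-main}
For each $\ep\in(0,1)$ there exists $\delta>0$ such that for every $n$ and every $\mathfrak w$,
\[
\PP\big[\op{mesh}(Q)\le\delta\ \text{ and }\ \dH(\phi(\gamma),\phi(\gamma'))>\ep\big]\le\ep .
\]
\end{thm}

Let $\mu_n$ be the image under $\phi$ of the normalized degree measure on the vertices, and let $\Pi_n$ be the conditional law of the compact set $\phi(\gamma)$ given $Q$.

\begin{cor}\label{cor-no-sle}
Suppose that $(\mu_n,\Pi_n)\to(\mu,\Pi)$ in law along a subsequence and that $\mu$ a.s.\ has full support. Then $\Pi$ is a.s.\ a point mass. In particular, there is no choice of length weights for which $\mu$ is an LQG area measure and $\Pi$ is the law of an SLE$_{8/3}$-type curve.
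\end{cor}

Convergence of the embedded maps to LQG entails the following two properties, which do not involve the SAW.
\begin{enumerate}
\item[(U1)] $\op{mesh}(Q)\to0$ in probability as $n\to\infty$.
\item[(U2)] For each $\ep>0$ there exists $\delta>0$ such that for large $n$, the following holds with probability at least $1-\ep$. Any two vertices in the same class of the bipartition of $Q$ whose images lie within distance $\delta$ are at graph distance at most $\ep n^{1/4}$.
\end{enumerate}

\begin{cor}\label{cor-metric}
If \textup{(U1)} holds, then $\dH(\phi(\gamma),\phi(\gamma'))\to0$ in probability, uniformly in $\mathfrak w$. If \textup{(U2)} also holds, the same is true of $n^{-1/4}$ times the Hausdorff distance between $\gamma$ and $\gamma'$ in the graph metric.
\end{cor}

The recent preprint~\cite{OpenAI} gives the joint convergence to LQG of the area measure and all graph distances for uniformized Fortuin--Kasteleyn maps. For cluster weight one these are uniform planar maps, which correspond to uniform quadrangulations under Tutte's bijection. The surface used there is obtained from $X(Q)$ by making the four quarters of each square equilateral. This is a uniformly quasiconformal change, which does not affect (U1) or (U2). So that preprint supplies the hypotheses of Corollary~\ref{cor-metric}. None of our proofs uses it.

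Without (U1) and (U2), we have the following statement in the graph metric. It rules out a non-degenerate quenched limit under the scaling of~\cite{GM-saw,GM-disk}, in which a macroscopic arc of the walk has of order $n^{1/2}$ edges. Let $D_{\ep,n}(\gamma,\gamma')$ be the number of edges of $\gamma$ whose endpoints both lie at graph distance more than $\ep n^{1/4}$ from $\gamma'$.

\begin{thm}\label{thm-steps}
For each $\ep>0$, we have $n^{-1/2}D_{\ep,n}(\gamma,\gamma')\to0$ in probability, uniformly in $\mathfrak w$.
\end{thm}

We do not identify the set near which the walk localizes. In particular, the limit of the law of the walk averaged over a uniform quadrangulation remains open.

\subsubsection{Localization for glued free Boltzmann quadrangulations}

For $l\ge2$, let $(Q^l,\gamma^l)$ be a rooted quadrangulation together with a self-avoiding loop of length $2l$ which starts with the root edge, chosen with probability proportional to $12^{-\#\mcl F(Q^l)}$. The two sides of the loop are independent free Boltzmann quadrangulations with simple boundary. Given $Q^l$, the loop is uniform.

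Rescale distances by $(2l)^{-1/2}$, the degree measure by $(18l^2)^{-1}$, and time along the loop by $(2l)^{-1}$. By~\cite[Theorem~1.5]{GM-disk}, $(Q^l,\gamma^l)$ then converges in law, in the Gromov--Hausdorff--Prokhorov--uniform (GHPU) topology, to two independent free Boltzmann Brownian disks glued along their boundaries.

\begin{thm}\label{thm-glued}
Let $\widetilde\gamma^l$ be a conditionally independent copy of $\gamma^l$ given $Q^l$. Then $l^{-1/2}$ times the Hausdorff distance between $\gamma^l$ and $\widetilde\gamma^l$ in the graph metric tends to zero in probability as $l\to\infty$.
\end{thm}

\subsection{Notational conventions}

The vertex, edge and face sets of a map $G$ are $\mcl V(G)$, $\mcl E(G)$ and $\mcl F(G)$. For an edge $e$, we let $\deg(e)$ be the larger of the degrees of its endpoints. The notation $a\preceq b$ means that $a\le Cb$, where $C$ depends only on parameters which have been fixed, and $a\asymp b$ means $a\preceq b\preceq a$. The letters $c$ and $C$ denote positive constants which may change from line to line. If $\nu$ is the law of a random set, then $\nu(e)$ is the probability that it contains $e$ and $\nu(e,f)$ is the probability that it contains both $e$ and $f$.

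\subsection{Outline}

Section~\ref{sec-anti} proves the localization criterion and does not involve planar maps. In Section~\ref{sec-skeleton} we show that the SAW on a quadrangulation is a SAW with random edge weights on a smaller map, which we call the skeleton. Section~\ref{sec-unif} contains the geometric estimates needed to check the criterion. The main one says that vertices of large degree occupy little area in the embedding. Section~\ref{sec-proofs} completes the proofs.

\section{Fluctuations of the free energy via overlaps}\label{sec-anti}

In this section we state the localization criterion, reduce it to an anti-concentration estimate, and prove that estimate, first for weak two-valued disorder and then in general.

\subsection{The localization criterion}

Fix $\theta_0\in(0,1/2)$. Constants in this section depend only on $\theta_0$. Let $\theta\in[\theta_0,1-\theta_0]$ and let $E$ be a finite set. Under $\PP_\theta$, let $(k_e)_{e\in E}$ be independent with
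\[
\PP_\theta[k_e=j]=(1-\theta)\theta^{j-1},\qquad j\ge1 .
\]
Let $\Gamma$ be a non-empty finite family of sets, with repetitions allowed and with weights $a(\gamma)>0$. For $\Gamma'\subset\Gamma$ put
\begin{equation}\label{eqn-Z}
Z(\Gamma'):=\sum_{\gamma\in\Gamma'}a(\gamma)\prod_{e\in\gamma\cap E}k_e,\qquad Z:=Z(\Gamma),\qquad\pi(\Gamma'):=Z(\Gamma')/Z .
\end{equation}

\begin{defn}
The \emph{overlap} of $\Gamma'$ in $U\subset E$ is defined by
\[
\Ov(\Gamma';U)^2:=\min_\nu\sum_{\gamma,\gamma'}\nu(\{\gamma\})\,\nu(\{\gamma'\})\,\#(\gamma\cap\gamma'\cap U)^2=\min_\nu\sum_{e,f\in U}\nu(e,f)^2 ,
\]
where $\nu$ ranges over probability measures on $\Gamma'$. We set $\Ov(\emptyset;U)=\infty$.
\end{defn}

\begin{prop}\label{prop-criterion}
There is a function $\omega$, depending only on $\theta_0$, with $\omega(M)\to0$ as $M\to\infty$ and the following property. Let $U\subset E$, let $\Gamma_0$ consist of the elements of $\Gamma$ which are disjoint from $U$, and let $\Gamma_1\subset\Gamma$ satisfy $\Ov(\Gamma_1;U)\ge M$. Then
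\[
\EE_\theta[\pi(\Gamma_0)\pi(\Gamma_1)]\le\omega(M)\qquad\text{and}\qquad\EE_\theta[Z\,\pi(\Gamma_0)\pi(\Gamma_1)]\le\omega(M)\,\EE_\theta[Z].
\]
\end{prop}

The first bound will be used for uniform maps and the second for the glued model. Both come from the next estimate.

\begin{prop}\label{prop-anti}
If $M$ is large enough and $\Ov(\Gamma;E)\ge M$, then
\[
\sup_{t\in\mathbb R}\PP_\theta\big[|\log Z-t|\le1\big]\le\omega_0(M):=\frac{C\log\log M}{\log M}.
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop-criterion}]
We may assume that $M$ is large and that $\Gamma_0,\Gamma_1$ are non-empty. Let $\Delta:=|\log Z(\Gamma_1)-\log Z(\Gamma_0)|$. Since $\pi(\Gamma_0)\pi(\Gamma_1)\le e^{-\Delta}$, for $T\in\mathbb N$ we have
\[
\pi(\Gamma_0)\pi(\Gamma_1)\le e^{-T}+\mathbf 1_{\Delta\le T},\qquad Z\,\pi(\Gamma_0)\pi(\Gamma_1)\le e^{-T}Z+Z(\Gamma_0)\mathbf 1_{\Delta\le T}.
\]
Condition on $(k_e)_{e\notin U}$. This determines $Z(\Gamma_0)$, and $Z(\Gamma_1)$ takes the form~\eqref{eqn-Z} with $U$ in place of $E$. By Proposition~\ref{prop-anti}, the conditional probability that $\Delta\le T$ is at most $T\omega_0(M)$. Take $T=\lceil\omega_0(M)^{-1/2}\rceil$.
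\end{proof}

\subsection{Weak two-valued disorder}

Call a symmetric matrix $A$ \emph{admissible} if it is positive semidefinite, has non-negative entries, and satisfies $\sum_{e,f}A_{ef}^2\le1$. For a set $S$ of indices, write $A[S]:=\sum_{e,f\in S}A_{ef}$.

\begin{lem}\label{lem-signs}
Let $A$ be an admissible matrix indexed by a finite set $V$. Let $\Gamma$ be a non-empty finite family of subsets of $V$, with weights $b(\gamma)>0$, such that $W\le A[\gamma]\le2W$ for each $\gamma\in\Gamma$. For $\beta\in(0,1]$ put
\[
F(\xi):=\log\sum_{\gamma\in\Gamma}b(\gamma)\exp\Big(\beta\sum_{e\in\gamma}\xi_e\Big),\qquad\xi\in\mathbb R^V .
\]
If $\xi$ is uniform on $\{-1,1\}^V$, then $\PP[|F(\xi)-t|\le1]\preceq\beta^2+\beta^{-4}W^{-1}$ for every $t\in\mathbb R$, with a universal constant.
\end{lem}

\begin{proof}
Multiplying the weights by $e^{-t}$, we may take $t=0$. Let $s(x):=(1+e^{-x})^{-1}$ and $\chi(x):=s(x)s(-\beta^2x)$. The function $\chi$ and its first three derivatives are bounded by universal constants, and
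\begin{equation}\label{eqn-chi}
|\chi'|\le\chi,\qquad\chi\ge c\mathbf 1_{[-1,1]},\qquad\chi'\ge c\mathbf 1_{[-1,1]}-\beta^2,\qquad\int_{\mathbb R}\chi\preceq\beta^{-2}.
\end{equation}
Put $\Psi(\xi):=\int_{-\infty}^{F(\xi)}\chi$, so that $0\le\Psi\preceq\beta^{-2}$. We will estimate the Hessian of $\Psi$, tested against $A$, in two ways.

Let $p_S=p_S(\xi)$ be the probability that $S\subset\gamma$ under the Gibbs measure associated with $F(\xi)$, and abbreviate $p_e=p_{\{e\}}$ and $p_{ef}=p_{\{e,f\}}$. Direct differentiation gives
\begin{equation}\label{eqn-derivs}
\partial_eF=\beta p_e,\qquad\partial_ep_S=\beta(p_{S\cup\{e\}}-p_Sp_e),\qquad\partial_e^2p_S=\beta(1-2p_e)\partial_ep_S .
\end{equation}
In particular $|\partial_ep_S|\le\beta p_S$ and $|\partial_e^2p_S|\le\beta^2p_S$. Also $\partial_e\partial_f\Psi=\beta^2g_{ef}$, where
\[
g_{ef}:=\chi'(F)\,p_ep_f+\chi(F)\,(p_{ef}-p_ep_f).
\]

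\emph{Lower bound.} Let $x:=\sum A_{ef}p_ep_f\ge0$ and $y:=\sum A_{ef}p_{ef}$. Then $y\in[W,2W]$, because $y$ is a Gibbs average of $A[\gamma]$. Moreover $y\ge x$, because $A$ and the covariance matrix $(p_{ef}-p_ep_f)$ are both positive semidefinite. By~\eqref{eqn-chi},
\begin{equation}\label{eqn-hess-lower}
\sum_{e,f}A_{ef}g_{ef}=\chi'(F)x+\chi(F)(y-x)\ge cW\mathbf 1_{|F|\le1}-2\beta^2W .
\end{equation}

\emph{Upper bound.} Fix $e\ne f$ and the coordinates of $\xi$ other than $\xi_e,\xi_f$. The conditional mean of $\beta^{-2}\Psi\xi_e\xi_f$ is the average of $g_{ef}$ over the square $[-1,1]^2$. The conditional mean of $g_{ef}$ is its average over the four corners. By the trapezoid rule, these differ by at most a constant times the supremum of $|\partial_e^2g_{ef}|+|\partial_f^2g_{ef}|$ on the square. By~\eqref{eqn-derivs}, these derivatives are $\preceq\beta^2(p_{ef}+p_ep_f)$, and each $p_S$ varies by a bounded factor on the square. Hence
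\[
\EE[g_{ef}]\le\beta^{-2}\EE[\Psi\xi_e\xi_f]+C\beta^2\EE[p_{ef}+p_ep_f].
\]
Multiply by $A_{ef}\ge0$ and sum. The Cauchy--Schwarz and Bessel inequalities give
\[
\sum_{e\ne f}A_{ef}\EE[g_{ef}]\preceq\beta^{-2}\|\Psi\|_\infty+\beta^2\EE[x+y]\preceq\beta^{-4}+\beta^2W .
\]
On the diagonal we have $g_{ee}\le\chi(F)p_e=\beta^{-1}\partial_e\Psi$. This last function varies by a bounded factor as $\xi_e$ ranges over $[-1,1]$, so $\EE[g_{ee}]\preceq\beta^{-1}\EE[\Psi\xi_e]$. Bessel's inequality gives $\sum_eA_{ee}\EE[g_{ee}]\preceq\beta^{-3}$. Comparing these two bounds with the expectation of~\eqref{eqn-hess-lower} proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-anti}}

Changing $k_e$ from $m$ to $m+1$ is a weak perturbation when $m$ is large. We split $\Gamma$ into classes, and apply Lemma~\ref{lem-signs} to each class with a suitable $m$. We may assume that every $\gamma\in\Gamma$ is a subset of $E$.

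\medskip\noindent\emph{Step 1: the matrix.} Let $B=(\nu(e,f))_{e,f\in E}$ for a measure $\nu$ which attains $\Ov(\Gamma;E)$. Thus $B$ is the point of least Hilbert--Schmidt norm in the convex hull of the matrices $\mathbf 1_\gamma\otimes\mathbf 1_\gamma$. It follows that $\langle B,\mathbf 1_\gamma\otimes\mathbf 1_\gamma\rangle\ge\|B\|^2$ for each $\gamma\in\Gamma$. So $A:=B/\|B\|$ is admissible and $A[\gamma]\ge M$ for each $\gamma\in\Gamma$.

Choose $\lambda\ge1$, depending only on $\theta_0$, with $(1-\theta)^2\theta^m\ge e^{-\lambda m}$ for all $m\ge1$. Let $m(\gamma)$ be the power of two $m$ for which
\[
e^{4\lambda m}\le A[\gamma]<e^{8\lambda m}.
\]
Its smallest value $m_0$ satisfies $m_0\succeq\log M$.

\medskip\noindent\emph{Step 2: a Gibbs sample has many elements with $k_e=m+1$.} Sample $(k_e)$ and then sample $\gamma$ from $\pi$. Condition on $\gamma$, and write $m=m(\gamma)$ and $\varrho=e^{-\lambda m}$. Let $e\in\gamma$. As a function of $k_e$ we have $Z=x+k_ey$ with $x\ge0$ and $y>0$. So given $\gamma$ and the other multiplicities, the law of $k_e$ is $\PP_\theta$ weighted by $h(j)=j/(x+jy)$. Since $h(1)\le h(j)\le jh(1)$, the conditional probability that $k_e=m+1$ is at least
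\[
\PP_\theta[k_e=m+1]/\EE_\theta[k_e]=(1-\theta)^2\theta^m\ge\varrho .
\]
Therefore $\{e\in\gamma:k_e=m+1\}$ stochastically dominates a set $S$ which contains each element of $\gamma$ independently with probability $\varrho$.

Let $y_e:=\sum_{f\in\gamma}A_{ef}$ and $Y:=\sum_{e\in S}y_e$. The Cauchy--Schwarz inequality for the form $A$ gives $y_e\le A[\gamma]^{1/2}$ and $A[S]\ge Y^2/A[\gamma]$. So $Y$ has mean $\varrho A[\gamma]$ and variance at most $\varrho A[\gamma]^{3/2}$. By Chebyshev's inequality,
\[
A[S]\ge\tfrac14\varrho^2A[\gamma]\ge\tfrac14e^{2\lambda m}
\]
except with probability at most $4\varrho^{-1}A[\gamma]^{-1/2}\le4e^{-\lambda m}$.

\medskip\noindent\emph{Step 3: the classes.} Give each $e\in E$ an independent coin with success probability $\theta$. Let $V_m$ be the set of $e$ for which either $k_e=m+1$, or $k_e=m$ and the coin succeeds. Given $V_m$ and $(k_e)_{e\notin V_m}$, the variables $(k_e)_{e\in V_m}$ are independent and uniform on $\{m,m+1\}$. That is, $k_e=\sqrt{m(m+1)}\,e^{\beta\xi_e}$ with independent signs $\xi_e$ and $\beta=\frac12\log(1+1/m)\asymp1/m$.

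Let $\Gamma_*$ be the set of $\gamma$ with $A[\gamma\cap V_{m(\gamma)}]<\frac14e^{2\lambda m(\gamma)}$. Since $A[\,\cdot\,]$ is increasing, Step~2 gives $\EE[\pi(\Gamma_*)]\le4e^{-\lambda m_0}$. The rest of $\Gamma$ is covered by the classes
\[
\Gamma_{m,j}:=\{\gamma:m(\gamma)=m,\ 2^j\le A[\gamma\cap V_m]<2^{j+1}\},
\]
where $m\ge m_0$ is a power of two and $\frac18e^{2\lambda m}\le2^j\le e^{8\lambda m}$. There are at most $Cm$ values of $j$ for each $m$. The class $\Gamma_{m,j}$ is determined by $V_m$, and the restriction of $A$ to $V_m$ is admissible. By Lemma~\ref{lem-signs}, applied conditionally, $\log Z(\Gamma_{m,j})$ lies in a given interval of length two with probability $\preceq m^{-2}+m^4e^{-2\lambda m}\preceq m^{-2}$.

Suppose that $|\log Z-t|\le1$ and $\pi(\Gamma_*)\le1/2$. For large $M$ we have $\sum_{m,j}m^{-2}<1/2$, so some class has $\pi(\Gamma_{m,j})\ge m^{-2}$. For that class, $\log Z(\Gamma_{m,j})\in[t-1-2\log m,\,t+1]$. Summing over powers of two $m\ge m_0$, we get
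\[
\PP_\theta\big[|\log Z-t|\le1\big]\preceq e^{-\lambda m_0}+\sum_m m\cdot\frac{\log m}{m^2}\preceq\frac{\log m_0}{m_0},
\]
which proves the proposition.\qed

\section{The skeleton of a quadrangulation}\label{sec-skeleton}

In this section we put both of our models in the form~\eqref{eqn-Z}. Here $Q$ is either an element of $\mcl Q_n$ or a possible value of $Q^l$.

\subsection{Bundles}

A \emph{leaf} is a vertex of degree one, and a \emph{leaf face} is a face incident to a leaf. We disregard the quadrangulations in which every face is a leaf face. They form an exponentially small fraction of $\mcl Q_n$ and carry no self-avoiding loop of length at least four.

In any other quadrangulation, a leaf face is enclosed by two parallel edges, and its leaf is attached to one of their two endpoints. The edges which are not incident to leaves are partitioned into \emph{bundles}: maximal sequences of parallel edges in which consecutive edges enclose a leaf face. A bundle of $k\ge1$ edges is described by a word of length $k-1$ in two letters, which records where its leaves are attached. A bundle is \emph{fixed} if one of its leaves is a marked vertex or if it contains the root edge.

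\begin{defn}
The \emph{skeleton} $G$ of $Q$ is the marked or rooted quadrangulation obtained by collapsing each bundle which is not fixed, with its leaf faces, to a single edge. The edges which arise in this way are \emph{free}, and the set of free edges is part of the data of $G$. A free edge is \emph{pendant} if one of its endpoints has degree one in $G$, and \emph{ordinary} otherwise. We write $k_e$ for the size of the bundle of a free edge $e$.
\end{defn}

The quadrangulations with skeleton $G$ are exactly those obtained by replacing each free edge by a bundle, of size at least two if the edge is pendant. Indeed, this condition says that no endpoint of a free edge becomes a leaf. Distinct choices of words give distinct maps, since the marks or the root leave no symmetries. Choosing one edge in each bundle realizes $G$ as an isometric subgraph of $Q$.

A walk or loop of the kinds we consider visits no unmarked leaf and uses at most one edge of each bundle. So it projects to a walk or loop in $G$ with the same vertices and length, and the number of lifts of a given projection is the product of $k_e$ over its free edges. A pendant edge can be used only if its endpoint of degree one is an end of the walk, and then every walk uses it. This gives the following.

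\begin{lem}\label{lem-project}
Given $Q$, the projection of the SAW to $G$ has the law $\pi$ of~\eqref{eqn-Z}, provided the total weight is positive. Here $E$ is the set of ordinary edges, and $\Gamma$ and the weights $a(\gamma)$ depend only on $G$ and on $\mathfrak w$ (or $l$). Each element of $\Gamma$ has at most five edges which are not ordinary.
\end{lem}

The five edges are the first, the last, and one in each of at most three fixed bundles.

\subsection{The law of the multiplicities}

In the glued model, each additional edge in a bundle costs a factor $1/12$ and can be added in two ways, and each map is weighted by its number of loops. Therefore:

\begin{lem}\label{lem-law-glued}
Given the skeleton of $Q^l$, the law of $(k_e)_{e\in E}$ has density $Z/\EE_{1/6}[Z]$ with respect to $\PP_{1/6}$.
\end{lem}

In the uniform model the sum of the multiplicities is prescribed. The pendant edges absorb this constraint.

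\begin{lem}\label{lem-law-uniform}
There are constants $\theta_0,C$ and, for each $n$, a set of skeletons which we call \emph{regular}, such that the following holds for $Q$ uniform on $\mcl Q_n$. The skeleton $G$ is regular with probability tending to one. If $G$ is regular, then $\EE[k_e\,|\,G]\le C$ for each free edge $e$, and the conditional law of $(k_e)_{e\in E}$ is at most $C\,\PP_\theta$ for some $\theta=\theta(G)\in[\theta_0,1-\theta_0]$.
\end{lem}

\begin{proof}
Let $N\le2n$ be the number of free edges. Define the excess of $e$ to be $k_e-1$ if $e$ is ordinary and $k_e-2$ if it is pendant. The total excess $S\le n$ is determined by $G$ and $n$. So is the total length of the words. Hence, given $G$, the excesses are uniform among the $N$-tuples of non-negative integers with sum $S$.

Call $G$ regular if $S$ and the number of pendant edges are both at least $n/200$. In this case $\EE[k_e\,|\,G]\le2+S/N\preceq1$, and $\theta:=S/(S+N)$ is bounded away from $0$ and $1$. The excesses are independent geometric variables with ratio $\theta$, conditioned on their sum being equal to its mean $S$. By the local limit theorem this event has probability $\succeq n^{-1/2}$. Its conditional probability given the ordinary excesses is $\preceq n^{-1/2}$, by the same theorem for the pendant excesses. Bayes' rule gives the density bound.

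It remains to show that $G$ is likely to be regular. Let $Y_n$ be the number of bundles of size three with an endpoint which belongs to no other bundle. Unless it is fixed, such a bundle gives a pendant edge of excess one. The three faces at that endpoint fill a $2$-gon, in one of four ways. Collapsing the $2$-gon to an edge, oriented away from the other endpoint of the bundle, gives an arbitrary rooted quadrangulation with $n-3$ faces. For large $n$ it leaves the other such bundles intact. Thus
\[
\EE[Y_n]=\frac{16n\,q_{n-3}}{q_n}\sim\frac n{108},\qquad\EE[Y_n(Y_n-1)]\le\EE[Y_n]\,\EE[Y_{n-3}] .
\]
So $Y_n/n\to1/108$ in probability. At most three bundles are fixed, which completes the proof.
\end{proof}

\section{Estimates for the uniformization}\label{sec-unif}

In Section~\ref{sec-distortion} we record distortion bounds whose constants are polynomial in the vertex degrees. In Section~\ref{sec-degree} we show that these polynomial factors are harmless on a uniform quadrangulation. We deduce a lower bound for overlaps in Section~\ref{sec-overlap}, and compare the embeddings of $Q$ and its skeleton in Section~\ref{sec-compare}.

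\subsection{Distortion bounds}\label{sec-distortion}

The diagonals cut each square of $X(Q)$ into four triangles. The \emph{diamond} $\Diamond_e$ of an edge $e$ is the union of the two closed triangles adjacent to $e$. The \emph{star} of a vertex $v$ is the union of the diamonds of the edges at $v$. It is a polygon with $\deg(v)$ sides, made of one half-square for each corner at $v$. Its interior is embedded in $X(Q)$, although boundary points may be identified.

For a meromorphic function $f$, write $f^\#=|f'|/(1+|f|^2)$. Let $z_e$ be the image under $\phi$ of the midpoint of $e$, and let $r(e)$ be the value of $\phi^\#$ at that midpoint, in a flat coordinate. Put $\rho(e):=\op{diam}\phi(\Diamond_e)$.

\begin{lem}\label{lem-koebe}
There are universal constants $\alpha,c>0$ such that the following hold for each $Q\in\mcl Q_n$.
\begin{enumerate}
\item[(a)] The caps of radius $c\,r(e)$ centered at the points $z_e$ are disjoint, and $c\,r(e)\le\op{mesh}(Q)$.
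\item[(b)] If $e$ and $f$ are incident to $v$, then $r(e)\le(2\deg v)^\alpha r(f)$.
\item[(c)] $\rho(e)\le(2\deg e)^\alpha r(e)$.
\item[(d)] If neither $v_0$ nor $v_1$ is an endpoint of $e$, the oscillation of $\log|\phi|$ on $\Diamond_e$ is at most $\alpha\log(2\deg e)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f$ be an injective meromorphic function on the unit disk which omits $0$ and $\infty$. By Koebe's theorems~\cite[Chapter~1]{Pom}, the functions $\log|f|$ and $\log((1-|w|^2)f^\#(w))$ are Lipschitz for the hyperbolic metric with a universal constant. Moreover, the image of $f$ contains a cap of radius $cf^\#(0)$ centered at $f(0)$. Composing with a M\"obius map which permutes $0,1,\infty$, we see that the assertions about $f^\#$ hold whenever $f$ omits two of these three points.

We apply this to $\phi$ in two kinds of charts. First, each point at distance at least $1/4$ from the vertices is the center of an embedded flat disk of a universal radius which contains no vertex. For the midpoint of $e$ we can take this disk inside $\Diamond_e$, which gives~(a).

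Second, the ball of radius $1/\sqrt2$ about a vertex of degree $d$ is an embedded cone of angle $d\pi/2$ containing no other vertex. The coordinate $w=(\sqrt2z)^{4/d}$ maps it conformally to the unit disk. The ball of radius $1/2$ becomes $\{|w|\le2^{-2/d}\}$, which has hyperbolic diameter $\preceq\log(2d)$. Its boundary contains the midpoints of the edges, and there the hyperbolic and flat metrics agree up to a universal factor. This gives~(b). It also gives the bounds in~(c) and~(d) on the part of $\Diamond_e$ within distance $1/2$ of an endpoint of $e$. Every other point of $\Diamond_e$ is joined to the midpoint of $e$ by a bounded chain of charts of the first kind.
\end{proof}

\subsection{Vertices of large degree occupy little area}\label{sec-degree}

A path crosses the star of a vertex using only two edges, however large the degree is. Such vertices could therefore weaken the effect of the edge weights. They are rare for the counting measure, but we need to know that they are rare for the area in the embedding. Define
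\[
\Theta_p(Q):=\sum_{e\in\mcl E(Q)}\deg(e)^p\rho(e)^2 .
\]

\begin{prop}\label{prop-degree}
For each $p\ge1$, the laws of $\Theta_p(Q)$, for $Q$ uniform on $\mcl Q_n$ and $n\in\mathbb N$, are tight.
\end{prop}

The idea is that a vertex of degree $d$ can be broken up in about $d^k$ ways by adding $k$ faces, while the area near it changes by a power of $d$ which does not depend on $k$.

Call a vertex $v$ \emph{dominant} if each of its neighbors has degree at most $\deg(v)^2$. Fix $k\ge3$. Let $v$ be dominant, of degree $d\ge2k$, and neither equal nor adjacent to a marked vertex. Let $U$ be its star, and let $S$ be a set of $k$ corners of the polygon $U$, no two of them consecutive. There are at least $c_kd^k$ such sets.

Delete $v$ and its edges, and join the successive points of $S$ by chords. The chords cut $U$ into a central $k$-gon and $k$ other polygons, each with between $3$ and $d$ sides. Put a new vertex in each polygon and join it to all corners of that polygon. The chords are not kept as edges: each is a diagonal of a new quadrilateral. We obtain $Q'\in\mcl Q_{n+k}$. Let $v^*$ be the vertex in the central polygon, and let $U'$ be the union of the stars of the $k+1$ new vertices. Erasing the sides of the star of $v^*$ undoes the construction, so $(Q,v,S)\mapsto(Q',v^*)$ is injective.

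\begin{lem}\label{lem-surgery}
There is a universal constant $\kappa$, not depending on $k$, such that
\[
\op{Area}(\phi_Q(U))\le d^\kappa\op{Area}(\phi_{Q'}(U')).
\]
\end{lem}

\begin{proof}
Draw both $U$ and $U'$ with straight lines in a regular $d$-gon inscribed in the unit circle, placing each interior vertex at the barycenter of the corners of its polygon. Any three corners of the $d$-gon span a triangle of area $\succeq d^{-3}$. By averaging, the same bound holds for every triangle of either drawing. So the affine map from a half-square to its triangle has dilatation $\preceq d^3$. Composing the two drawings gives a $K$-quasiconformal homeomorphism $g:X(Q)\to X(Q')$, with $K\preceq d^6$, which takes $U$ to $U'$ and is the identity outside $U$.

Let $u:=\log|\phi_Q|$, $u':=\log|\phi_{Q'}|\circ g$ and $h:=u-u'$. The logarithmic singularities at $v_0$ and $v_1$ cancel. Thus $h$ is continuous, has finite Dirichlet energy, is harmonic outside $U$, and vanishes at $v_2$. All vertices in $U$ and $U'$ have degree at most $d^2+2k\le2d^2$. By Lemma~\ref{lem-koebe}(d), the oscillations of $u$ and $u'$ on $U$ are $\preceq\log d$. The maximum principle then gives $\sup|h|\preceq\log d$. Hence
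\begin{equation}\label{eqn-levels}
|u(x)-u'(y)|\preceq\log d\qquad\text{for all }x,y\in U .
\end{equation}

Let $\mcl D$ be the Dirichlet form of $X(Q)$, and let $\mcl D'$ be the pullback under $g$ of that of $X(Q')$. A subscript $U$ denotes the integral over $U$. The two forms agree outside $U$, and $K^{-1}\mcl D_U\le\mcl D'_U\le K\mcl D_U$. By Green's formula, $\mcl D(u,h)$ and $\mcl D'(u',h)$ both equal $2\pi(h(v_1)-h(v_0))$. Therefore
\[
\mcl D(h,h)=\mcl D'_U(u',h)-\mcl D_U(u',h)\le K\,\mcl D_U(u',u')^{1/2}\,\mcl D(h,h)^{1/2}.
\]
It follows that
\begin{equation}\label{eqn-energy}
\mcl D_U(u,u)\le(1+K)^2\mcl D_U(u',u')\le4K^3\mcl D'_U(u',u').
\end{equation}
The pullback of spherical area under $\phi_Q$ has density $|\nabla u|^2/(2\cosh u)^2$, and similarly for $Q'$. So the lemma follows from~\eqref{eqn-levels} and~\eqref{eqn-energy}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-degree}]
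Let $s(v)$ be the minimum of $r(e)^2$ over the edges at $v$, and put $\Sigma_p:=\sum_v\deg(v)^ps(v)$. By Lemma~\ref{lem-koebe}(a) we have $\Sigma_0\preceq1$. By parts~(b) and~(c), $\Theta_p\preceq\Sigma_{p+4\alpha+1}$. It therefore suffices to prove that $\Sigma_p$ is tight for $p>4\alpha+2$.

If $v$ is not dominant, it has a neighbor $w$ with $\deg(w)>\deg(v)^2$, and then
\[
\deg(v)^ps(v)\le\deg(w)^{p/2}(2\deg w)^{2\alpha}s(w).
\]
Each $w$ arises at most $\deg(w)$ times. So the vertices which are not dominant contribute at most $C\Sigma_{p/2+2\alpha+1}\le\frac12\Sigma_p+C_p$, and we need only bound the contribution of the dominant ones.

Fix an integer $k\ge p+\kappa+3$. Vertices of degree less than $2k$ contribute a bounded amount. The largest degree of a vertex equal or adjacent to a marked vertex is tight. This follows from the local convergence of uniform rooted quadrangulations~\cite{Krikun}, since the law of a uniform vertex is at most four times that of the root vertex. So these vertices make a tight contribution.

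Let $V_d(Q)$ be the set of remaining dominant vertices of degree $d$. For $v\in V_d(Q)$ and any choice of $S$, Lemmas~\ref{lem-koebe} and~\ref{lem-surgery} give
\[
s(v)\preceq\op{Area}(\phi_Q(U))\le d^\kappa\op{Area}(\phi_{Q'}(U')).
\]
We sum this over $(Q,v,S)$ with $d$ fixed. Almost every point of $X(Q')$ lies in exactly two stars. If it lies in $U'$, then one of these either is the star of $v^*$, or has at most $d$ sides and shares one of them with the star of $v^*$. So for a given $Q'$, the point lies in $U'$ for at most $2(d+1)$ choices of $v^*$. By injectivity,
\[
c_kd^k\sum_{Q\in\mcl Q_n}\sum_{v\in V_d(Q)}s(v)\preceq d^{\kappa+1}\,\#\mcl Q_{n+k}\le C_kd^{\kappa+1}\,\#\mcl Q_n .
\]
Thus $\EE\big[\sum_{v\in V_d(Q)}d^ps(v)\big]\preceq d^{-2}$, which is summable in $d$.
\end{proof}

\subsection{Macroscopic paths have large overlap}\label{sec-overlap}

The next lemma is deterministic. The first moment of the overlap of two macroscopic paths can be bounded, as for random straight lines. The second moment receives a contribution from every scale.

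\begin{lem}\label{lem-overlap}
For all $\ep,\Lambda,M>0$ there exists $\delta>0$ with the following property. Suppose that $\Theta_1(Q)\le\Lambda$ and $\op{mesh}(Q)\le\delta$. Let $\nu$ be a probability measure on SAWs in $Q$ whose endpoints have images at distance at least $\ep$. Then $\sum_{e,f}\nu(e,f)^2\ge M^2$.
\end{lem}

\begin{proof}
Suppose that the sum is less than $M^2$. In particular $\sum_e\nu(e)^2\le M^2$. Write $\rho(\gamma):=\sum_{e\in\gamma}\rho(e)$, so that $\rho(\gamma)\ge\ep$ for $\nu$-a.e.\ $\gamma$.

Let $D:=16M^2\Lambda/\ep^2$ and call $e$ \emph{good} if $\deg(e)\le D$. The sum of $\rho(e)^2$ over the other edges is at most $\Lambda/D$. By the Cauchy--Schwarz inequality, their expected contribution to $\rho(\gamma)$ is at most $M(\Lambda/D)^{1/2}=\ep/4$. So with $\nu$-probability at least $1/2$, good edges carry at least half of $\rho(\gamma)$.

By Lemma~\ref{lem-koebe}(a) and~(c), there is $C_D\ge1$ such that good edges have $\rho(e)\le C_D\delta$ and
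\begin{equation}\label{eqn-packing}
\sum_{f\text{ good}}\rho(f)^2\,\mathbf 1_{\op{dist}(z,z_f)\le2s}\le C_Ds^2\qquad\text{for all }z\in\Chat\text{ and }s\ge\delta .
\end{equation}
Let $\mcl S$ be the set of powers of two in $[C_D\delta,\ep]$ and let $J:=\#\mcl S$. For good edges $e,f$ define
\[
B_{ef}:=\rho(e)\rho(f)\sum_{s\in\mcl S}s^{-1}\mathbf 1_{\op{dist}(z_e,z_f)\le2s},
\]
and set $B_{ef}=0$ otherwise. By~\eqref{eqn-packing},
\[
\sum_{e,f}B_{ef}^2\le\Lambda C_D\sum_{s,s'\in\mcl S}\frac{\min(s,s')^2}{ss'}\le3\Lambda C_DJ .
\]

Consider a path for which good edges carry at least half of $\rho(\gamma)$, and let $s\in\mcl S$. Lay out its edges as consecutive intervals of lengths $\rho(e)$, and group them according to the interval $[is,(i+1)s)$ containing their left endpoint. There are at most $2\rho(\gamma)/s$ groups, and two good edges in the same group satisfy $\op{dist}(z_e,z_f)\le2s$. By the Cauchy--Schwarz inequality, scale $s$ contributes at least
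\[
s^{-1}\frac{(\rho(\gamma)/2)^2}{2\rho(\gamma)/s}\ge\frac\ep8
\]
to $\sum_{e,f\in\gamma}B_{ef}$. Consequently
\[
\frac{\ep J}{16}\le\sum_{e,f}B_{ef}\,\nu(e,f)\le M(3\Lambda C_DJ)^{1/2}.
\]
Since $J\to\infty$ as $\delta\to0$, this is false for small $\delta$.
\end{proof}

\subsection{Comparing the embeddings of a quadrangulation and its skeleton}\label{sec-compare}

The regions to which we apply Proposition~\ref{prop-criterion} must not depend on the multiplicities. We will define them using the uniformization $\phi_G$ of the skeleton.

\begin{lem}\label{lem-compare}
For each $\ep>0$ there is a modulus of continuity such that for large $n$, the following holds with probability at least $1-\ep$. There is a homeomorphism $H$ of $\Chat$ with $H\circ\phi_G=\phi_Q$ on $\mcl V(G)$, and both $H$ and $H^{-1}$ have this modulus of continuity.
\end{lem}

\begin{proof}
For a free edge $e$ of $G$, let $R_e\subset X(Q)$ consist of the two triangles of $\Diamond_e$ and the $k_e-1$ leaf faces between them. For the other edges, set $R_e=\Diamond_e$ and $k_e=1$.

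Each of these triangles and leaf faces is a $2$-gon whose tips are the endpoints of $e$. There are finitely many shapes, so each is uniformly bi-Lipschitz to a fixed spherical lune, by a map which has constant speed on both sides. Thus $\Diamond_e$ is a union of two lunes and $R_e$ is a union of $k_e+1$ lunes. Stretching the longitude gives a map $\Diamond_e\to R_e$ with dilatation $\preceq k_e$ which is the identity on the boundary. These maps combine to a homeomorphism $g:X(G)\to X(Q)$.

The quasiconformal map $H:=\phi_Q\circ g\circ\phi_G^{-1}$ fixes $0,1,\infty$, and
\[
\int|DH|^2\preceq\sum_ek_e\op{Area}(\phi_Q(R_e))\preceq\Theta_1(Q),\qquad\int|DH^{-1}|^2\preceq\sum_ek_e\op{Area}(\phi_G(\Diamond_e)).
\]
Here we used that $R_e$ is a union of diamonds of edges $f$ of $Q$ with $\deg(f)\ge k_e$. The first energy is tight by Proposition~\ref{prop-degree}. The second is tight by Lemma~\ref{lem-law-uniform}, since its conditional mean given a regular $G$ is bounded.

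We conclude with the Courant--Lebesgue argument. Suppose that $H$ has energy at most $\Lambda$. For each $z$ and each small $t$, integration in polar coordinates gives a circle about $z$, of radius in $[t,\sqrt t]$, whose image has length $\preceq(\Lambda/\log(1/t))^{1/2}$. One complementary component of this image has comparably small diameter. It cannot be the image of the exterior of the circle, which contains two of the three fixed points. So it contains the image of the cap of radius $t$ about $z$. The same argument applies to $H^{-1}$.
\end{proof}

\section{Proofs of the main results}\label{sec-proofs}

In this section we identify walks with their projections to the skeleton and use the notation of Lemma~\ref{lem-project}. Whether the total weight vanishes is determined by $G$, and in that case there is nothing to prove.

\subsection{Proof of Theorem~\ref{thm-main} and its corollaries}

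\begin{proof}[Proof of Theorem~\ref{thm-main}]
Every quadrangulation has positive mesh, so by decreasing $\delta$ we may assume that $n$ is large. By Lemma~\ref{lem-law-uniform}, Proposition~\ref{prop-degree} and Lemma~\ref{lem-compare}, we can choose $\Lambda,\ep_1,\ep_2>0$, depending only on $\ep$, so that the following event $\mcl A$ has probability at least $1-\ep/2$. The skeleton is regular, $\Theta_1(Q)\le\Lambda$, and for all $x,y\in\mcl V(G)$,
\begin{align}
\op{dist}(\phi_Q(x),\phi_Q(y))>\ep\ &\Longrightarrow\ \op{dist}(\phi_G(x),\phi_G(y))>4\ep_1,\label{eqn-forward}\\
\op{dist}(\phi_G(x),\phi_G(y))\ge\ep_1\ &\Longrightarrow\ \op{dist}(\phi_Q(x),\phi_Q(y))\ge\ep_2.\label{eqn-backward}
\end{align}

Cover $\Chat$ by caps $B_1,\dots,B_L$ of radius $\ep_1$, and let $2B_i$ be the concentric caps of radius $2\ep_1$. Locate the vertices of $G$ using $\phi_G$. Let $U_i$ be the set of ordinary edges with an endpoint in $2B_i$. Let $\Gamma_0^i$ be the set of walks which avoid $U_i$, and let $\Gamma_1^i$ be the set of walks which have a vertex in $B_i$ and a vertex outside $2B_i$. All of these are determined by $G$. For $M>0$, let $\mcl B$ be the event that $G$ is regular and $\Ov(\Gamma_1^i;U_i)\ge M$ for each $i$. This event also depends only on $G$.

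Let $\delta$ be given by Lemma~\ref{lem-overlap} with parameters $\ep_2,\Lambda,M+5$. We claim that
\begin{equation}\label{eqn-inclusion}
\mcl A\cap\{\op{mesh}(Q)\le\delta\}\subset\mcl B .
\end{equation}
Each element of $\Gamma_1^i$ has a subpath which starts in $B_i$ and stops at its first vertex outside $2B_i$. View it as a path in $Q$ through a fixed inclusion of $G$ in $Q$. By~\eqref{eqn-backward}, Lemma~\ref{lem-overlap} applies to any probability measure on these subpaths. All but five edges of each subpath belong to $U_i$, so Minkowski's inequality gives~\eqref{eqn-inclusion}.

Now suppose that $\mcl A$ occurs and $\dH(\phi_Q(\gamma),\phi_Q(\gamma'))>\ep$. By~\eqref{eqn-forward}, one of the walks, say $\gamma$, has a vertex at distance more than $4\ep_1$ from every vertex of $\gamma'$ in the embedding $\phi_G$. This vertex lies in some $B_i$. Then $\gamma'$ has no vertex in $2B_i$, so $\gamma'\in\Gamma_0^i$. Both walks contain $v_0$, so $\gamma\in\Gamma_1^i$.

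By~\eqref{eqn-inclusion}, the probability in the theorem is therefore at most
\[
\frac\ep2+2\sum_{i=1}^L\EE\big[\mathbf 1_{\mcl B}\,\pi(\Gamma_0^i)\pi(\Gamma_1^i)\big]\le\frac\ep2+2LC\omega(M).
\]
In the last step we conditioned on $G$ and used Lemma~\ref{lem-law-uniform} and Proposition~\ref{prop-criterion}. It remains to choose $M$ with $2LC\omega(M)\le\ep/2$. None of these choices depends on $\mathfrak w$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor-no-sle} and~\ref{cor-metric}]
If $\mu_n$ converges in law to a measure with full support, then $\op{mesh}(Q)\to0$ in probability. Theorem~\ref{thm-main} gives $\EE\iint\dH\,d\Pi_n\,d\Pi_n\to0$. The double integral is a bounded continuous function of $\Pi_n$, and it vanishes only at point masses. This proves Corollary~\ref{cor-no-sle}.

The first assertion of Corollary~\ref{cor-metric} is immediate from Theorem~\ref{thm-main}. For each $D\ge1$, Lemma~\ref{lem-koebe} gives
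\[
\max_e\rho(e)\le C_D\op{mesh}(Q)+(\Theta_1(Q)/D)^{1/2}.
\]
So (U1) and Proposition~\ref{prop-degree} imply that $\max_e\rho(e)\to0$ in probability. With high probability, each vertex of either walk is then close in the embedding to a vertex of the other walk in the same class of the bipartition. Now apply (U2).
\end{proof}

\subsection{Proofs of Theorems~\ref{thm-steps} and~\ref{thm-glued}}

For paths with at least of order $n^{1/2}$ edges, recurrence can take the place of the estimates of Section~\ref{sec-unif}. We treat the two models together, setting $Q=Q^l$, $(\gamma,\gamma')=(\gamma^l,\widetilde\gamma^l)$ and $n=l^2$ in the glued model.

Call an edge \emph{$(K,S)$-resistive} if one of its endpoints $v$ lies in a set of at most $S$ vertices such that the effective resistance from $v$ to the complement of the set is at least $K$. This is a local property, since the set can be taken to be connected.

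\begin{lem}\label{lem-resistive}
In either model, for all $K\ge1$ and $\zeta>0$ there exists $S$ such that for large $n$, with probability at least $1-\zeta$, at most $n/K$ edges of $Q$ fail to be $(K,S)$-resistive.
\end{lem}

\begin{proof}
In both models $\#\mcl E(Q)/n$ is tight. So it suffices to show that the maps rooted at a uniform oriented edge are tight for the local topology, and that every subsequential limit is recurrent. We use the theorem of Gurel-Gurevich and Nachmias~\cite{GN}: a local limit of finite planar graphs, rooted according to the stationary measure, is a.s.\ recurrent if its root degree has an exponential tail. (Multiple edges can be removed by subdivision.) In the uniform model the limit is the UIPQ~\cite{Krikun}, whose recurrence is proved in~\cite{GN}.

In the glued model, GHPU convergence shows that $\#\mcl E(Q)\ge cl^2$ with probability close to one when $c$ is small, so we may condition on this event. It also shows that the total degree of the vertices on the loop is $o(l^2)$ in probability, because the boundary of a Brownian disk has zero mass.

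Before conditioning, let $N_j$ be the expected number of oriented edges whose initial vertex is off the loop and has degree at least $j$. Then $N_1\preceq l^2$, since the expected size of a free Boltzmann quadrangulation of perimeter $2l$ is of order $l^2$~\cite[Section~3.3]{GM-disk}. Let $j\ge2$, let $e_1$ be such an edge, and let $e_1,\dots,e_j$ be consecutive around its initial vertex. Cut along $e_1$ and $e_j$ to open a new quadrilateral. The copy of the vertex which carries $e_1,\dots,e_j$ now has degree exactly $j$. This operation is injective, preserves the loop, and adds one face. Hence $N_j\le12(N_j-N_{j+1})$, so $N_j\preceq l^2(11/12)^j$.

The root degree is therefore tight, and its limit laws have exponential tails. Tightness of the degree under the stationary measure implies local tightness~\cite{BLS}, so~\cite{GN} applies.
\end{proof}

\begin{lem}\label{lem-steps}
In either model, $n^{-1/2}D_{\ep,n}(\gamma,\gamma')\to0$ in probability for each $\ep>0$. In the uniform model this holds uniformly in $\mathfrak w$.
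\end{lem}

\begin{proof}
Fix $\eta,\zeta>0$. The rescaled maps converge in the Gromov--Hausdorff topology, by~\cite{LeGall,Miermont} in the uniform model and by~\cite{GM-disk} in the glued model. So there exists $L\ge1$ such that for large $n$, with probability at least $1-\zeta$:
\begin{enumerate}
\item[(i)] $G$ has at most $Ln$ edges, its vertices can be partitioned into sets $V_1,\dots,V_L$ of diameter at most $\ep n^{1/4}/4$, and in the uniform model $G$ is regular.
\end{enumerate}
Let $K\ge1$ and take $S$ from Lemma~\ref{lem-resistive}. Resistances increase on passing from $Q$ to its subgraph $G$. So with probability at least $1-\zeta$:
\begin{enumerate}
\item[(ii)] all but $n/K$ edges of $G$ are $(K,S)$-resistive in $G$.
\end{enumerate}
Condition on a skeleton satisfying (i) and (ii), and fix a partition. Let $U_i'$ be the set of edges with an endpoint in $V_i$, and let $U_i$ be the set of edges with an endpoint within distance $\ep n^{1/4}/2$ of $V_i$. Let $\Gamma_0^i$ consist of the walks which avoid $U_i\cap E$, and let $\Gamma_1^i$ consist of those with at least $\eta n^{1/2}/L$ edges in $U_i'$. If $D_{\ep,n}(\gamma,\gamma')\ge\eta n^{1/2}$, then $\gamma\in\Gamma_1^i$ and $\gamma'\in\Gamma_0^i$ for some $i$.

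Let $\nu$ be a probability measure on $\Gamma_1^i$, and let $e\in U_i'$ be resistive with $\nu(e)>0$. For large $n$, a walk sampled from $\nu$ conditioned to contain $e$ has more than $S$ vertices. So it contains a subpath from $v$ to the complement of the set in the definition of resistivity, with at most $S$ edges. This subpath lies in $U_i$. Averaging the subpaths gives a unit flow whose value on $f$ is at most $\nu(e,f)/\nu(e)$ in absolute value. By Thomson's principle,
\[
\sum_{f\in U_i}\nu(e,f)^2\ge K\nu(e)^2 .
\]
For any other $e\in U_i'$, the left side is at least $\nu(e)^2$.

We have $\sum_{e\in U_i'}\nu(e)\ge\eta n^{1/2}/L$. At least half of this sum comes from the resistive edges, of which there are at most $Ln$, or from the other edges, of which there are at most $n/K$. In both cases the Cauchy--Schwarz inequality gives
\[
\sum_{e,f\in U_i}\nu(e,f)^2\ge\frac{\eta^2K}{4L^3}.
\]
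By the last assertion of Lemma~\ref{lem-project}, $\Ov(\Gamma_1^i;U_i\cap E)\ge M:=(\eta^2K/4L^3)^{1/2}-5$.

In the uniform model, apply Lemma~\ref{lem-law-uniform} and the first bound of Proposition~\ref{prop-criterion}. In the glued model, apply Lemma~\ref{lem-law-glued} and the second bound. In both cases we obtain, for large $n$,
\[
\PP\big[D_{\ep,n}(\gamma,\gamma')\ge\eta n^{1/2}\big]\le2\zeta+CL\omega(M).
\]
Since $L$ does not depend on $K$, we conclude by taking $K$ large and $\zeta$ small.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-steps} and~\ref{thm-glued}]
Theorem~\ref{thm-steps} is the uniform case of Lemma~\ref{lem-steps}.

In the glued model, GHPU convergence implies that the rescaled loops are equicontinuous in probability. Given $\ep,\zeta>0$, we can therefore find $\eta>0$ such that for large $l$, with probability at least $1-\zeta$, every arc of $\gamma^l$ with $\lceil\eta l\rceil$ edges has diameter at most $\ep l^{1/2}$. On this event, if $\gamma^l$ has a vertex at distance more than $2\ep l^{1/2}$ from $\widetilde\gamma^l$, then $D_{\ep,l^2}(\gamma^l,\widetilde\gamma^l)\ge\eta l$. By Lemma~\ref{lem-steps}, the probability of the latter tends to zero. The two loops are exchangeable, so Theorem~\ref{thm-glued} follows.
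\end{proof}

\end{document}
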